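\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Fixed Points of Finite Groups on Compact Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\sub}{\subset}
\newcommand{\pa}{\partial}
\newcommand{\mc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\E}{\mathbf E}
\newcommand{\m}{\mathfrak m}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Schauder's theorem gives a fixed point for every continuous action of a cyclic group on a compact convex set. We determine all the finite groups with this property. They are the extensions of a cyclic group by a $q$-group, and the groups $(A\times C)\rtimes Q$ with factors of coprime orders, where $A$ is an abelian $p$-group, $C$ is cyclic, and the $q$-group $Q$ acts on $C$ by powers of $c\mapsto c^p$. Every other finite group acts on the Hilbert cube without fixed points. The obstruction is an Euler characteristic, which we detect by Morava $E$-theory.
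\end{abstract}

\section{Introduction}

Two classical theorems give fixed points for continuous actions of a finite group on a compact convex set. Schauder's theorem applies to cyclic groups, and Smith theory \cite[Chapter III]{bredon} applies to $p$-groups. On the other hand, Floyd and Richardson \cite{fr} found an action of $A_5$ on a disk with no fixed point. For smooth actions on disks, Oliver \cite{oliver} found the exact dividing line.

\begin{theorem*}[Oliver]
A finite group $G$ has a fixed point in every smooth action on a disk if and only if there are subgroups $P\lhd H\lhd G$, such that $H/P$ is cyclic, and $P$ and $G/H$ have prime power orders.
\end{theorem*}

Our purpose is to find the dividing line in the setting of Schauder's theorem. We say that $G$ has the {\em fixed point property} if every action of $G$ by homeomorphisms on a non-empty compact convex subset of a locally convex space has a fixed point. Monod, Tamuz and Teryoshin \cite{mtt} recently studied this property, and its relation to actions on the Hilbert cube. See van Mill and West \cite{vmw} for the related problem of fixed sets of semifree actions.

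Oliver finds a fixed point by computing the Euler characteristics of the fixed sets of $P$ and $H$. On the Hilbert cube, these sets can be wild, and the computation is not available. It turns out that the answer is also different.

\begin{theorem}\label{main}
The following are equivalent for a finite group $G$.
\begin{enumerate}
\item $G$ has the fixed point property.
\item Every $G$-action on the Hilbert cube has a fixed point.
\item Every $G$-action on a compact metrizable AR has a fixed point.
\item For some prime $q$, we have $G=N\rtimes Q$, where $Q$ is a $q$-group, $N$ is abelian of order prime to $q$, and one of the following holds.
\begin{enumerate}
\item $N$ is cyclic.
\item $N=A\times C$, where $A$ is a Sylow $p$-subgroup of $N$, $C$ is cyclic, and each element of $Q$ acts on $C$ by a power of $c\mapsto c^p$.
\end{enumerate}
\end{enumerate}
\end{theorem}

For example, the dihedral groups, $A_4$, and $S_3\times S_3$ have the fixed point property. The groups $S_4$ and ${\bb Z}_7\rtimes{\rm Aut}({\bb Z}_7)$ act on the Hilbert cube without fixed points, although they satisfy Oliver's condition. The answer also depends on congruences between the primes: ${\bb Z}_p^2\times S_3$ has the fixed point property if and only if $p\not\equiv 1$ mod $3$.

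To explain the obstruction, we need actions that are coherent only up to a finite order. Let $E_m$ be the join of $m$ copies of $G$, with $E_0=\emptyset$. The group $G$ freely permutes the simplices of $E_m$.

\begin{definition*}
A {\em bundle} over $E_m$ is a functor $\sigma\mapsto M(\sigma)$ from the poset of simplices of $E_m$ to spaces homotopy equivalent to finite complexes, together with a compatible action $g\colon M(\sigma)\to M(g\sigma)$ of $G$, such that all the maps $M(\sigma')\to M(\sigma)$ are homotopy equivalences.
\end{definition*}

Two bundles are {\em equivalent} if they are connected by equivariant natural transformations that are termwise homotopy equivalences. Thus a bundle is a model for a fibration over $E_m/G$. A $G$-space whose underlying space has finite homotopy type gives a constant bundle.

Consider the Grothendieck group of equivalence classes of pointed bundles, with the relation $[M]=[M']+[M'']$ for each cofibration sequence $M'\to M\to M''$. Divide by the classes of the induced spaces $G_+\wedge_HM$, for all proper subgroups $H$. Let $n_m$ be the order of $[S^0]$ in the quotient, with $n_m=0$ if the order is infinite.

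\begin{theorem}\label{empty}
Suppose the order of $G$ is not a prime power. If $n_m=1$ for all $m\ge1$, then $G$ acts on a compact metrizable AR without fixed points.
\end{theorem}

We will see that $n_m=1$ for every group outside the list in Theorem \ref{main}. The other half of the classification is the following.

\begin{theorem}\label{nonempty}
If $G$ satisfies the fourth condition of Theorem \ref{main}, then every $G$-action on a compact metrizable AR has a fixed point.
\end{theorem}

\begin{remark}
Equivariant maps of degree $0$ were first used to remove fixed points by Conner and Floyd \cite{cf}. We use the mapping torus of such a map to replace a fixed circle, as Cappell, Weinberger and Yan \cite{cwy} do. Our relations from Grassmannians are analogous to the use of flag varieties for Swan induction by Clausen, Mathew, Naumann and Noel \cite{cmnn}. The proof of Theorem \ref{nonempty} uses a controlled Euler characteristic, in the spirit of Quinn \cite{quinn} and Dwyer, Weiss and Williams \cite{dww}, in a form supplied by Efimov \cite{ef1,ef2}. The idea that Morava $E$-theory sees the fixed sets of abelian $p$-groups is due to Hopkins, Kuhn and Ravenel \cite{hkr}.
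\end{remark}

In Section \ref{s-approx}, we turn the condition $n_m=1$ into approximate actions on contractible spaces. In Section \ref{s-empty}, we assemble these into an exact action and prove Theorem \ref{empty}. In Section \ref{s-obstr}, we study the prime factors of $n_m$. In Section \ref{s-nonempty}, we prove Theorem \ref{nonempty} and deduce Theorem \ref{main}.

\section{Approximate Actions}
\label{s-approx}

In this section and the next, the order of $G$ is not a prime power.

Let $L_j$ be the unit sphere in the sum of $2j$ copies of the reduced real regular representation. Then $L_i*L_j=L_{i+j}$, and the isotropy groups of $L_j$ are exactly the proper subgroups. By slices and a partition of unity, every compact $G$-space without fixed points has a $G$-map to some $L_j$.

The sphere $L_j$ has an equivariant self-map $e$ of degree $0$. The mapping torus $\Theta$ of such a map on $L_1$ has no fixed point, and the invariant projection $\Theta\to S^1$ is a homotopy equivalence. See \cite[Section 4]{cwy}, and also \cite{bartsch}.

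\begin{definition*}
A bundle $T$ is {\em controlled over} a $G$-space $L$ if the $T(\sigma)$ are compact ANRs with compatible equivariant maps to $L$, and all the maps $T(\sigma')\to T(\sigma)$ are fiber homotopy equivalences over $L$. A bundle has {\em level} $\le j$ if it is equivalent to one controlled over $L_j$.
\end{definition*}

Control is preserved by composing with a $G$-map $L\to L'$. For a subcomplex $F\sub E_m$, let $T(F)$ be the homotopy colimit over the simplices of $F$. It is a compact ANR, and it has a $G$-action if $F$ is invariant.

\begin{lemma}\label{level}
There is $j_0$, depending only on $G$, such that the following hold.
\begin{enumerate}
\item For every bundle $M$, the bundle $M\times S^1$ has level $\le j_0$.
\item If the $H_i$ are proper subgroups, and the $M_i$ are $H_i$-spaces of finite homotopy type, then the finite union $\bigsqcup G\times_{H_i}M_i$ has level $\le1$.
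\item If $M_0,M_1,M_2$ have level $\le j$, then the homotopy pushout of any diagram $M_1\leftarrow M_0\to M_2$ has level $\le 2j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on the orbits of simplices, every bundle is equivalent to one whose values are finite complexes. Then $M\times\Theta$ is controlled over $\Theta$, which maps to some $L_{j_0}$. This proves the first part. Similarly, the bundle in the second part has a model controlled over $\bigsqcup G/H_i$, which maps to $L_1$.

For the third part, let $T_i$ be controlled models, with maps $f_i\colon T_i\to L_j$. Replace $T_0(\sigma)$ by the homotopy colimit over the faces of $\sigma$. Then $T_0$ is a cofibrant diagram, so the given maps are represented by maps of bundles $h_i\colon T_0\to T_i$. For $i=1,2$, let $T_i'$ be the mapping cylinder of $L_j\times T_i\to T_i$. It is controlled over $L_j*L_j$ by $(x,y,t)\mapsto(1-t)x+tf_i(y)$. If $T_0$ is controlled over the first copy of $L_j$, then $(f_0,h_i)\colon T_0\to L_j\times T_i\sub T_i'$ commutes with the control. Therefore the double mapping cylinder of $T_1'\leftarrow T_0\to T_2'$ is controlled over $L_{2j}$.
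\end{proof}

The essential point of the next lemma is that the level does not depend on $m$. The cancellation in the proof is a version of Heller's criterion \cite{heller}.

\begin{lemma}\label{uniform}
There is $j$, depending only on $G$, such that $n_m=1$ implies that the one point bundle over $E_m$ has level $\le j$.
\end{lemma}

\begin{proof}
Call a pointed bundle $M$ {\em bounded} if the level of $M\vee S^1$ is bounded by a constant depending only on $G$. The constant may grow at each application of Lemma \ref{level}, but we make only a fixed number of applications.

Since $S^1$ has level $\le j_0$, the third part of Lemma \ref{level} shows that the wedge of two bounded bundles is bounded. So is the cone of a map between them, and so is a suspension. In particular, if $M\vee M'$ and $M'$ are bounded, then $M$ is bounded. Using constant maps to the left hand circle in
\[
S^1\leftarrow S^1\to M\times S^1,\qquad
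S^1\leftarrow\textstyle\bigsqcup G/H_i\to\bigsqcup G\times_{H_i}M_i,
\]
we see that $M\wedge S^1_+$ is bounded for every $M$, and that any finite wedge of spaces induced from proper subgroups is bounded. Therefore $\Sigma M\vee\Sigma^2M\simeq\Sigma(M\wedge S^1_+)$ is always bounded. For a cofibration sequence $M'\to M\to M''$, the bundle $\Sigma^2(M\vee\Sigma M'\vee\Sigma M'')$ is the cone of a map
\[
\Sigma M''\vee\Sigma^2M''\to\Sigma^2M'\vee\Sigma^3M',
\]
and is also bounded.

Suppose $n_m=1$. We write $[S^0]$ as a sum of defining relations, and collect the terms of the same sign into wedges. This gives cofibration sequences $M_i'\to M_i\to M_i''$ and wedges $I_i$ of induced spaces, $i=1,2$, such that
\[
S^0\vee I_1\vee M_1\vee M_2'\vee M_2''
\simeq I_2\vee M_2\vee M_1'\vee M_1''.
\]
Add $\Sigma M_1'\vee\Sigma M_1''\vee\Sigma M_2'\vee\Sigma M_2''$ to both sides, and suspend twice. The right side becomes a wedge of four bounded bundles. The left side becomes the wedge of $S^2$ and four bounded bundles. Therefore $S^2$ is bounded.

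Finally, $S^2\vee S^1\vee S^1$ is the homotopy pushout of two constant maps $S^1\leftarrow S^1\to S^1$. The homotopy pushout of the projections $S^2\vee S^1\leftarrow(S^2\vee S^1)\vee S^1\to S^1$ is contractible.
\end{proof}

\section{Empty Fixed Set}
\label{s-empty}

We prove Theorem \ref{empty}. Let $L=L_j$ be given by Lemma \ref{uniform}, and let $e\colon L\to L$ be a $G$-map of degree $0$.

\begin{lemma}\label{null}
Suppose $F$ is a finite free $G$-complex, and $d>\dim F$. Then the map $L\times F\to L$, $(x,v)\mapsto e^d(x)$, is $G$-homotopic to a map independent of $x$.
\end{lemma}

\begin{proof}
Suppose a $G$-map $h(x,v)$ is independent of $x$ over the $(i-1)$-skeleton of $F$. Over one $i$-cell in each orbit, we deform $h(e(x),v)$ by a null-homotopy of $e$. The deformation is stationary over the boundary of the cell, and extends equivariantly. The result is independent of $x$ over the $i$-skeleton. We start with $h(x,v)=x$ and induct.
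\end{proof}

Let $Z=L*L$, a round sphere. A {\em space under $Z$} is a compact ANR $Y\supset Z$ with a retraction $r\colon Y\to Z$. Maps and homotopies are the identity on $Z$, and cofibers are formed relative to $Z$. The {\em size} of a map $h$ is the distance between $rh$ and $r$, and the size of a homotopy is the largest size of its stages. A map is {\em null} if it is homotopic to $r$. When we say that the maps in a sequence are null, or are equivalences, we require that the sizes of all the maps and homotopies involved tend to $0$.

Consider a zig-zag $Y_0,Y_1,Y_2,\dots$, in which consecutive terms are joined by a {\em forward} arrow $Y_s\to Y_{s+1}$ or a {\em backward} arrow $Y_s\leftarrow Y_{s+1}$. Assume the sizes are less than $\pi$ and tend to $0$. Let $\hat Y$ be the union of the mapping cylinders, with each $Z\times[0,1]$ collapsed to $Z$. We extend $r$ to $\hat Y$ along shortest geodesics. Then we give $\hat Y$ the topology of a closed subset of $Z\times(\hat Y-Z)^+$, where $+$ is the one point compactification. Thus $\hat Y$ is compact and metrizable.

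Suppose a map or homotopy between such telescopes is continuous on finite parts, changes the index $s$ by a bounded amount, and has size tending to $0$ with $s$. Then it is continuous. Therefore the usual operations on mapping telescopes preserve the homotopy type of $\hat Y$ rel $Z$. We may replace terms by equivalent ones and arrows by homotopic ones, reverse equivalences, and compose boundedly many consecutive arrows.

\begin{lemma}\label{telescope}
Suppose $Y_s'\to Y_s\to Y_s''$ is a cofibration sequence of zig-zags, satisfying the following for some $\nu$.
\begin{enumerate}
\item The backward arrows of $Y'$ and the forward arrows of $Y''$ are equivalences.
\item After these arrows are reversed, all but finitely many composites of $\nu$ consecutive arrows in $Y'$ and in $Y''$ are null.
\end{enumerate}
Then $\hat Y$ is an ANR, and is homotopy equivalent to $Y_0''$ rel $Y_0$.
\end{lemma}

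\begin{proof}
The telescope of forward arrows that are equal to $r$ is a wedge along $Z$ of cones. Therefore $\hat Y'\simeq Z$, and the map from $\hat Y$ to the mapping cone $\hat Y''$ is a homotopy equivalence. In the same way, $\hat Y''$ is equivalent to the wedge of a finite backward telescope and a sequence of cones. Therefore $\hat Y''\simeq Y_0''$. The equivalences respect $Y_0$.

Since $Z$ is a strong neighborhood deformation retract of $Y_0''$, it is also one of $\hat Y$. Moreover, $Z$ and $\hat Y-Z$ are ANRs. By the theorem of Kruse and Liebnitz \cite{kl}, these properties imply that $\hat Y$ is an ANR.
\end{proof}

For maps $W\to D\xrightarrow{\gamma}Z$, let $Y(D,W)$ be the double mapping cylinder of $D\leftarrow W\to Z$. It is a space under $Z$. A homotopy of $\gamma$ with tracks of length $\epsilon$ gives an equivalence of size $\le\epsilon$ between the corresponding spaces, natural in the pair $(D,W)$. We call this a {\em slide}.

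\begin{proof}[Proof of Theorem \ref{empty}]
The idea is to use two approximate actions at a time. One of them keeps us away from fixed points while the other is exchanged for a better one.

Let $a_k=k(k+1)/2$. By Lemma \ref{uniform}, there is a bundle $T_k$ over $E_{a_k+1}$, with contractible values and with control $f_k\colon T_k\to L$. Let $\Delta$ be the bundle whose value at $\sigma$ is the simplex $\sigma$. By contractibility, there is a map of bundles $s_k\colon\Delta\to T_k$. We apply Lemma \ref{null} to $F=\Delta(E_{a_k+1})$, and replace $f_k$ by $e^df_k$. Then we have a $G$-homotopy
\begin{equation}\label{homotopy}
e^d(x)\simeq f_ks_k(v),\qquad (x,v)\in L\times F.
\end{equation}

{\em The spaces.} The zig-zag is built in stages $k=1,2,\dots$. Let $B=L\times L$. In stage $k$, we use the following bundles, which are controlled over $B$:
\[
F_1=T_k\times T_{k+1}\ \to\ F_2=T_k\times L\ \to\ F_3=L\times L.
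\]
For $a_k\ge a\ge b\ge c\ge0$, let $W(a,b,c)$ be the homotopy colimit of
\begin{equation}\label{W}
F_1(E_a)\leftarrow F_1(E_b)\to F_2(E_b)\leftarrow F_2(E_c)\to F_3(E_c).
\end{equation}
For $0\le t\le\pi/2$, define $\gamma_t\colon B\to Z$ by $\gamma_t(x,y)=(x\cos t,y\sin t)$ for odd $k$, and $\gamma_t(x,y)=(y\sin t,x\cos t)$ for even $k$. We get $G$-spaces $Y(B,W(a,b,c))$ under $Z$, depending on $t$.

{\em The arrows.} Stage $k$ starts at $t=0$ and $a=b=a_{k-1}$, and has $k$ steps. Each step consists of three arrows:
\begin{itemize}
\item the forward inclusion that increases $a$ by $1$;
\item the backward inclusion that decreases each of $b,c$ by $1$, if it is positive;
\item the slide that increases $t$ by $\pi/2k$.
\end{itemize}
The first stage starts at $(0,0,0)$. If a stage ends at $(a,b,c)$, then the next one starts at $(a,a,b)$. For large $k$, we have $a_{k-2}\ge2k-1$, so both $b$ and $c$ decrease at every step.

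We join stage $k$ to stage $k+1$ as follows. Let $W$ be the last space \eqref{W} of stage $k$, and let $W^+$ be the first one of stage $k+1$. Let $\tilde W$ be defined like $W^+$, with every bundle multiplied by $\Delta$. The projection $\tilde W\to W^+$ is a fiber homotopy equivalence over $B$. We also have a $G$-map $\tilde W\to W$. It forgets the second factor of each $F_i$, moves the first factor to the second place, and uses $s_k$ to fill the first place. Its image lies in the part
\[
(T_k\times T_{k+1})(E_a)\leftarrow(T_k\times T_{k+1})(E_b)\to(T_k\times L)(E_b)
\]
of $W$. Up to the homotopy \eqref{homotopy}, it covers the map $(y,x)\mapsto(e^d(x),y)$ of $B$. Here the maps to $Z$ depend only on $y$, which the homotopy does not move. Therefore we get equivariant arrows of size $0$,
\begin{equation}\label{junction}
Y(B,W)\leftarrow Y(B,\tilde W)\to Y(B,W^+).
\end{equation}
This completes the zig-zag. The compact $G$-space $\hat Y$ has a $G$-map $r$ to $Z$, so it has no fixed point.

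{\em The homotopy type.} We now forget the action. Let $J\sub E_{a_k+1}$ be a cone on $E_{a_k}$. In stage $k$, let $D$ be obtained from \eqref{W} by replacing $E_a,E_b,E_c$ with $J$. We use the same $J$ for $\tilde W$. The map $D\to B$ is a fiber homotopy equivalence, so we may replace $Y(B,W)$ by $Y(D,W)$. The arrows are defined on these pairs as well, because $s_k$ and \eqref{homotopy} are defined over $J$.

Let $D_1\sub D_2\sub D$ be the parts given by the first term and by the first three terms of the diagram. Let
\[
Y'=Y(D_1,F_1(E_a)),\qquad Y''=Y(D,D_1\cup W).
\]
Then $Y''$ is equivalent to the cofiber of $Y'\to Y(D,W)$. For a subcomplex $J'\sub J$, the natural map $F_i(J')\to F_i(J)\times J'$ is a fiber homotopy equivalence over $B$. This gives natural equivalences
\begin{align*}
Y'&\simeq Y\big(F_1(J)\times(J,E_a)\big),\\
Y(D_2,D_1\cup(W\cap D_2))&\simeq Y\big((F_2(J),F_1(J))\times(J,E_b)\big),\\
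Y(D,D_2\cup W)&\simeq Y\big((F_3(J),F_2(J))\times(J,E_c)\big),
\end{align*}
where maps are made into inclusions by mapping cylinders. The last two spaces are a subspace of $Y''$ and its cofiber.

Since $E_{i+1}$ contains a cone on $E_i$, the inclusion $(J,E_i)\to(J,E_{i+1})$ deforms rel $E_i$ into $E_{i+1}$. Therefore increasing $a$ is null on $Y'$, and is an equivalence on $Y''$. Decreasing $b$ and $c$ is the identity on $Y'$. For large $k$, it is null on the subspace of $Y''$ and on the cofiber, so the composite of two such arrows is null on $Y''$. The slides are natural equivalences, with sizes tending to $0$.

The forward arrow in \eqref{junction} is an equivalence on both $Y'$ and $Y''$. The backward arrow preserves $D_1$, where it is induced by
\[
T_{k+1}\times T_{k+2}\times\Delta\to T_k\times T_{k+1}.
\]
This is the identity on $T_{k+1}$, which carries the map to $Z$, and the other factors are contractible. Therefore it is an equivalence on $Y'$.

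By Lemma \ref{telescope}, $\hat Y$ is an ANR equivalent to $Y_0''$ rel $Y_0$. At the start, $W$ is empty and $D_1$ is contractible. Therefore $Y_0=B\sqcup Z$, and $\hat Y$ is equivalent rel $Y_0$ to $Y_0$ with an arc joining $B$ to $Z$.

{\em The absolute retract.} Let $X_0$ be the double mapping cylinder of
\[
\Theta\leftarrow Z\times\Theta\to Z\times S^1.
\]
It has no fixed point, and $X_0\to S^1$ is a homotopy equivalence. We attach $\hat Y\times[0,1]$ to $Z\times S^1\sub X_0$ along $Y_0\times[0,1]\cup\hat Y\times\{0,1\}$. The attaching map takes $(y,t)$ to $(r(y),\exp(2\pi it))$ if $y\in B$, and to $(r(y),1)$ otherwise. The result $X$ is a compact $G$-space without fixed points, and is an ANR by the adjunction theorem \cite[Chapter V]{borsuk}. Up to homotopy, $X$ is $S^1$ with a $2$-cell attached by a map of degree $\pm1$. Therefore $X$ is contractible, and is an AR.
\end{proof}

\section{Prime Factors of the Obstruction}
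\label{s-obstr}

We show that Theorem \ref{empty} applies to all the groups outside our list.

\begin{lemma}\label{prime}
If a prime $q$ divides $n_m$ for some $m\ge1$, then $G$ satisfies the fourth condition of Theorem \ref{main} with this $q$.
\end{lemma}

\begin{proof}
In the group defining $n_m$, the cell filtration shows that a finite pointed $G$-complex $M$ has class $\tilde\chi(M^G)[S^0]$. We use three kinds of relations.

First, let $V$ be an irreducible complex representation of dimension $d$. The flat bundle $V\times_GE_m$ has trivial reduced Chern character, so $kV\times_GE_m$ is trivial for some $k>0$. Then the Grassmannians ${\rm Gr}_i(kV)$ and ${\rm Gr}_i({\bb C}^{kd})$ give equivalent bundles. The fixed set of the first is ${\rm Gr}_{i/d}({\bb C}^k)$ if $d$ divides $i$, and is empty otherwise. Comparing the Euler characteristics for all $i$, we get
\[
(1+t^d)^k=(1+t)^{kd}\quad\text{in }{\bb F}_q[t].
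\]
Hence $1+t^d=(1+t)^d$, and $d$ is a power of $q$. A group whose irreducible degrees are all powers of $q$ has an abelian normal $q$-complement \cite[Theorem 6.9]{isaacs}. This gives $G=N\rtimes Q$.

Second, suppose $G$ has a subgroup $H\cong{\bb Z}_p^2$. Let $H_0,\dots,H_p$ be its subgroups of order $p$. The differences of the augmentations give a complex
\[
0\to{\bb Z}H\to\textstyle\bigoplus_i{\bb Z}[H/H_i]\to{\bb Z}^p\to0,
\]
which is exact after inverting $p$. We realize the second map by an $H$-map between wedges of $2$-spheres. By the Hurewicz theorem, we can attach a free orbit of $4$-cells to the cone to realize the first map. We get a finite pointed $H$-complex $M$, with $\tilde\chi(M^H)=p$. Let $M_p$ be the smash product of copies of $M$ indexed by $G/H$, with its natural $G$-action. Then $M_p^G\cong M^H$, so $[M_p]=p[S^0]$. Moreover, $M_p$ is simply connected, and its reduced homology is a finite $p$-group.

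If $N$ had non-cyclic Sylow subgroups for two primes $p,p'$, then $M_p\wedge M_{p'}$ would be contractible, and $n_m$ would divide $pp'$. This is impossible. Therefore either $N$ is cyclic, and we are done, or $N=A\times C$, with $A$ a non-cyclic Sylow $p$-subgroup and $C$ cyclic.

Third, suppose $Q$ does not act on $C$ by powers of $c\mapsto c^p$. Then $\Gamma=G/A$ has order prime to $p$, and is not $q$-elementary relative to the $p$-adic field ${\bb Q}_p$. By the Witt--Berman induction theorem \cite[Section 12.6]{serre}, some multiple $l\cdot1$ of the trivial representation, with $l$ prime to $q$, is an integral combination of ${\bb Q}_p$-representations induced from proper subgroups. Since $p$ does not divide $|\Gamma|$, we get an isomorphism of lattices over the $p$-adic integers $\hat{\bb Z}_p$,
\[
\hat{\bb Z}_p^{\,l}\oplus\textstyle\bigoplus{\rm Ind}_{\Gamma_i}^\Gamma V_i\cong\bigoplus{\rm Ind}_{\Gamma_j'}^\Gamma V_j',
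\qquad \Gamma_i,\Gamma_j'\ne\Gamma.
\]
All these lattices are cohomologically trivial. So they have free resolutions of length one, of infinite rank, over the integral group rings \cite[Section VI.8]{brown}. We realize the resolutions by pointed Moore spaces with free cells in dimensions $2$ and $3$, and we realize the isomorphism by a $\Gamma$-map. Then we smash with $M_p$. All the spaces become simply connected with finite reduced homology, so they have finite homotopy type. The summand $\hat{\bb Z}_p$ gives a bundle equivalent to $\Sigma^2M_p$, and the other summands give induced spaces. Therefore $n_m$ divides $lp$, a contradiction.
\end{proof}

\section{Non-empty Fixed Set}
\label{s-nonempty}

We prove Theorem \ref{nonempty}. Categories in this section are stable $\infty$-categories. For a compactly generated category, $K$ denotes the nonconnective $K$-theory of its compact objects.

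We use the following facts about localizing motives over a rigid, compactly generated symmetric monoidal category $\mc E$. There is a functor $\mc U$, from dualizable $\mc E$-modules and strongly continuous $\mc E$-linear functors to a stable category, with three properties. (A functor is strongly continuous if it and its right adjoint preserve colimits.)
\begin{itemize}
\item $\mc U$ takes short exact sequences to cofibration sequences \cite{ef1,ef2}.
\item $\mc U({\rm Shv}({\bb R}^d)\otimes\mc B)=\Sigma^{-d}\mc U(\mc B)$ \cite[Section 10]{ef1}.
\item On compactly generated modules, $\mc U$ is symmetric monoidal, and the mapping spectrum from $\mc U(\mc E)$ to $\mc U(\mc B)$ is $K(\mc B)$ \cite{bgt,hss}.
\end{itemize}

Let $\mc C$ be a compactly generated category, with an action of a finite group $\Gamma$ whose order is invertible in $\mc C$. A $\mc C$-valued cosheaf $\alpha$ on a finite complex is {\em tame} if $\alpha(U)\to\alpha(U')$ factors through a compact object whenever $\bar U\sub U'$.

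\begin{lemma}\label{local}
Suppose $K_j(\mc C^{hH})$ is uniquely $q$-divisible for all $j<0$ and $H\sub\Gamma$. Suppose $\alpha,\alpha'$ are tame equivariant cosheaves on a finite $\Gamma$-complex $B$, which are equivariantly equivalent outside an invariant subcomplex $B'$. Then
\[
[\alpha(B)]-[\alpha'(B)]\in qK_0(\mc C^{h\Gamma})+\sum_{x\in B'}{\rm Ind}_{\Gamma_x}^\Gamma K_0(\mc C^{h\Gamma_x}).
\]
\end{lemma}

\begin{proof}
Let $\mc S(Y)$ be the category of $\Gamma$-equivariant sheaves of ${\bb S}[1/|\Gamma|]$-modules on $Y$, and let $\mc E=\mc S({\rm pt})$. A cosheaf extends to a functor on sheaves, with right adjoint $M\mapsto{\rm Hom}(\alpha(-),M)$. By tameness, the stalks of this adjoint preserve colimits. Therefore $\alpha,\alpha'$ give strongly continuous $\mc E$-linear functors $\mc S(B)\to\mc C^{h\Gamma}$, which agree on $\mc S(B-B')$. The difference of the induced maps of motives factors through $\mc U(\mc S(B'))$. This gives an element of $\pi_0F$, where
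\[
F={\rm Hom}\big(\mc U(\mc S(B')),\mc U(\mc C^{h\Gamma})\big).
\]
Its value on the constant sheaf is $[\alpha(B)]-[\alpha'(B)]$.

We filter $F$ by the skeleta of $B'$. The $\mc E$-module $\mc S(\Gamma/H)$ is smooth, proper and self-dual. Therefore a cell $\Gamma/H\times{\bb R}^d$ contributes $\Sigma^dK(\mc C^{hH})$. On the bottom part $F_0$ of the filtration, evaluation on the constant sheaf is induction.

By the assumption, each $K(\mc C^{hH})/q$ is connective. Hence $\pi_0(F/F_0)$ is $q$-divisible. Since $\pi_{-1}F_0$ has no $q$-torsion, the exact sequence of the pair shows that $\pi_0F$ is the sum of $q\pi_0F$ and the image of $\pi_0F_0$.
\end{proof}

Now let $G=(A\times C)\rtimes Q$ be as in Theorem \ref{main}, where we take $A=1$ if $N$ is cyclic. Let $\Gamma=C\rtimes Q$, and let $c$ generate $C$. We need a field $\kappa$ with a $Q$-action and a primitive $|C|$-th root of unity $\zeta$, such that $gcg^{-1}=c^u$ implies $g\zeta=\zeta^u$.

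If $A=1$, then we take $\kappa={\bb Q}(\zeta)$. If $A\ne1$, then the condition on the action of $Q$ says exactly that ${\bb F}_p(\zeta)$ has such an action. We adjoin variables that are freely permuted by $Q$, and let $\kappa$ be the perfection of the resulting field. In this case, $Q$ acts faithfully on $\kappa$.

For a finite dimensional $\kappa$-vector space $V$ with a semilinear $\Gamma$-action, let $V_j$ be the $\zeta^j$-eigenspace of $c$. By the choice of the action, $V_j$ is $Q$-invariant. Let $\omega=\exp(2\pi i/|C|)$, and define the additive invariant
\[
\tau(V)=\sum_j\omega^j\dim V_j\in{\bb Z}[\omega]/q.
\]
Then $\tau(V)=0$ if $V$ is induced from a proper subgroup $H$. Indeed, if $C\not\sub H$, then the sum is the value at $c$ of a character induced from a proper subgroup of $C$. If $C\sub H$, then each $\dim V_j$ is divisible by $[\Gamma:H]$, and hence by $q$.

Suppose $A\ne1$ has rank $n$. Let $\E$ be the Morava $E$-theory of the Honda formal group of height $n$ over $\kappa$. It is an ${\bb E}_\infty$-ring on which $Q$ acts through $\kappa$ \cite{lurie}. We have $\E_*=W(\kappa)[[u_1,\dots,u_{n-1}]][u^{\pm1}]$, where $Q$ fixes the $u_i$, the element $u$, and the coordinate of the formal group. Let $\m=(p,u_1,\dots,u_{n-1})$, and let $\mc C$ be the category of $\m$-power torsion $\E$-modules. A compact object $M$ of $\mc C^{h\Gamma}$ has homotopy groups of finite length. Using composition factors, we define $\tau(M)=\tau(\pi_0M)-\tau(\pi_1M)$.

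\begin{lemma}\label{negative}
The groups $K_j(\mc C^{hH})$ are uniquely $q$-divisible for $j<0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the twisted group ring of $H$ over the connective cover of $\E$. Both $\pi_*\Lambda$ and $\pi_0\Lambda$ are regular noetherian rings. Let $\mc B$ be the category of perfect $\m$-power torsion $\Lambda$-modules. Those with bounded homotopy form a subcategory with a bounded $t$-structure and a noetherian heart. Its negative $K$-groups vanish by \cite{agh}. The quotient is obtained by inverting $u$. Therefore $K_j(\mc B)=K_j(\mc C^{hH})$ for $j<0$.

Let $\mc B'$ be the category of perfect $\m$-power torsion $\pi_0\Lambda$-modules. Its negative $K$-groups vanish for the same reason. Each simple module is $V/\m V$ for a projective $\pi_0\Lambda$-module $V$, and the Koszul complex of $V$ lifts to $\mc B$. So $K_0(\mc B)\to K_0(\mc B')$ is onto. It remains to show that the fiber of $K(\mc B)\to K(\mc B')$ vanishes mod $q$.

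By localization, this is the total fiber of the cube of relative $K$-theories of $\Lambda[I^{-1}]\to\pi_0\Lambda[I^{-1}]$, for $I\sub\{p,u_1,\dots,u_{n-1}\}$. By \cite{dgm}, relative $K$-theory agrees here with relative topological cyclic homology. Mod $q$, the latter is not changed by inverting $p$. Therefore the total fiber vanishes mod $q$.
\end{proof}

We recall the cohomology of abelian groups from \cite[Section 5]{hkr}. We have
\[
R=\E^0(B(A/pA))=\E_0[[x_1,\dots,x_n]]/([p](x_1),\dots,[p](x_n)).
\]
The ring $R$ is finite free over $\E_0$, and $\E^0(BA)$ is free over $R$ of rank a power of $p$. Let $f\in R^Q$ be a positive power of the product of the Euler classes $x_\lambda$ of all the non-trivial characters $\lambda$ of $A/pA$.

\begin{lemma}\label{parameter}
There are regular sequences $y=(y_1,\dots,y_n)$ and $y'=(y_1',\dots,y_n')$ on $R$, consisting of elements of $R^Q$, such that $y_i\equiv y_i'$ mod $f$, and the lengths of $R/(y)$ and $R/(y')$ differ by $1$.
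\end{lemma}

\begin{proof}
Let $D$ be the image of $R$ in $R[1/f]$, which is Drinfeld's ring of level structures \cite{drinfeld}. It is non-zero, finite and torsion-free over $\E_0$. The differences of the $x_\lambda$ are units in $D[1/f]$. So the Weierstrass polynomial of $[p](x)$ is $\prod_\lambda(x-x_\lambda)$ over $D$, where the trivial character is included. The lower coefficients of this polynomial generate $\m$. Therefore $x_1,\dots,x_n$ generate the maximal ideal of $D$, and $D$ is regular of dimension $n$.

Since $Q$ acts faithfully on $\kappa$, Galois descent shows that $R$ and $D$ are the unramified extensions of $R^Q$ and $D^Q$ obtained by tensoring with $W(\kappa)$. Thus $R^Q$ is Cohen--Macaulay, $D^Q$ is regular, and we may compute lengths over $R^Q$.

By prime avoidance, we choose $y_1,\dots,y_{n-1}$ to be part of a system of parameters of $R^Q$, part of a regular system of parameters of $D^Q$, and a system of parameters of $D^Q/f$. Then $S=R^Q/(y_1,\dots,y_{n-1})$ is Cohen--Macaulay of dimension one. The corresponding quotient $O$ of $D^Q$ is a discrete valuation ring, and $S[1/f]=O[1/f]$ is its field of fractions.

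Let $t$ be a parameter of $S$. Then $S[1/f]$ is a factor of the Artinian ring $S[1/t]$. Let $w\in S[1/t]$ be a uniformizer of $O$ in this factor, and $1$ in the other factors. For large $a$, we have $t^a(w-1)\in fS$. We take $y_n,y_n'$ to be lifts of $t^a,t^aw$ that are congruent mod $f$, and we take $y_i'=y_i$ for $i<n$. The difference of the lengths is the order of $w$, which is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonempty}]
Suppose $G$ acts on a compact AR $X$ without fixed points. Then $X^A$ has a $\Gamma$-map to the boundary $B'$ of the unit disk $B$ in a representation of $\Gamma$ with no non-zero fixed vector. By extending and rescaling, we get a $G$-map $\phi\colon X\to B$ that takes a neighborhood of $X^A$ into $B'$. Let $X_U=\phi^{-1}(U)$. If $\bar U\sub U'$, then $X_U$ has compact closure in the ANR $X_{U'}$. So $X_U\to X_{U'}$ factors up to unequivariant homotopy through a finite complex.

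First suppose $A=1$. Then $U\mapsto C_*(X_U;\kappa)$ is a tame cosheaf that vanishes outside $B'$. The twisted group rings $\kappa\rtimes H$ are semisimple, and have no negative $K$-groups. We apply Lemma \ref{local} to the derived category of $\kappa$, with $\alpha'=0$. We get $\tau(\kappa)=0$, although $\tau(\kappa)=1$.

Now suppose $A\ne1$. The set $X_{B-B'}$ is covered by finitely many $A$-invariant open sets, each mapping to an orbit $A/A'$ of size $p$. On each of them, some $x_\lambda$ vanishes. Therefore we can choose the power $f$ to vanish in the Borel cohomology $\E_A^0(X_{B-B'})$.

Let $y,y'$ be given by Lemma \ref{parameter}. We regard their entries as elements of $\E^0(BA)^\Gamma=\pi_0\E^{hG}$, that is, as equivariant self-maps of $\E$. Let $P,P'$ be the associated Koszul objects. They are $G$-equivariant $\E$-modules, whose underlying modules are compact in $\mc C$. Define $\Gamma$-equivariant cosheaves on $B$ by
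\[
\alpha(U)=(P\wedge X_{U+})_{hA},\qquad\alpha'(U)=(P'\wedge X_{U+})_{hA}.
\]
The classes $y_i$ and $y_i'$ agree in $\E_G^0(X_{B-B'})=\E_A^0(X_{B-B'})^\Gamma$. So $P$ and $P'$ are equivalent as equivariant local systems on $X_{B-B'}$. Therefore $\alpha$ and $\alpha'$ are equivalent outside $B'$.

Next we prove tameness, by the nilpotence argument of Greenlees and Sadofsky \cite{gs}. The $A$-equivariant endomorphisms of $P$ form an $\E^0(BA)$-module of finite length. So the Euler class of each character $\lambda$ of $A$ is nilpotent on $P$. By the Thom isomorphism, $P$ is an $A$-equivariant retract of $P\wedge S(k\lambda)_+$ for large $k$. Using a generating set of characters, we find that $P$ is a retract of $P\wedge F_+$ for a finite free $A$-complex $F$.

Therefore $\alpha(U)$ is naturally a retract of an object with a finite filtration, whose quotients are finite sums of suspensions of $P\wedge X_{U+}$. Given $\bar U\sub U'$, we insert a long chain of open sets between $U$ and $U'$, each containing the closure of the previous one. Modulo compact objects, each inclusion is zero on the quotients of the filtration. So the composite is zero modulo compact objects, which means that it factors through one. Thus $\alpha$ is tame, and so is $\alpha'$.

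The same retraction shows that the norm map $P_{hA}\to P^{hA}$ is an equivalence. Since $X$ is contractible, we get $\pi_0\alpha(B)=\E^0(BA)/(y)$ and $\pi_1\alpha(B)=0$, and similarly for $\alpha'$. The group $C$ acts trivially on these modules, so $\tau$ is their length mod $q$. By Lemma \ref{parameter}, $\tau(\alpha(B))-\tau(\alpha'(B))$ is a power of $p$, up to sign. By Lemmas \ref{local} and \ref{negative}, it is $0$ in ${\bb Z}[\omega]/q$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first condition implies the second, because the Hilbert cube $I^\infty$ is convex. The second implies the third, because $X\times I^\infty\cong I^\infty$ for every compact metrizable AR $X$ \cite{chapman}.

Suppose the fourth condition fails. Then the order of $G$ is not a prime power, and Lemma \ref{prime} gives $n_m=1$ for all $m$. By Theorem \ref{empty}, the third condition fails. Together with Theorem \ref{nonempty}, this shows that the third and fourth conditions are equivalent.

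Finally, the third condition implies the first by a separable reduction (compare \cite{mtt}). Suppose $G$ acts on a compact convex set $X$ without fixed points. By compactness, there are finitely many continuous affine functions, such that on each orbit, one of them is not constant. By the Stone--Weierstrass theorem, we can enlarge them to a countable family of affine functions that generates a $G$-invariant closed algebra. The image of $X$ under this family is a compact metrizable convex set, and hence an AR. It carries a $G$-action without fixed points.
\end{proof}

\end{document}
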